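\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,bbm,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\ad{\operatorname{ad}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\gr{\operatorname{gr}}
\def\init{\operatorname{in}}
\def\Lie{\operatorname{Lie}}
\def\Mat{\operatorname{Mat}}
\def\op{\mathrm{op}}
\def\kk{\mathbbm k}
\def\Z{\mathbb Z}
\def\g{\mathfrak g}
\def\fa{\mathfrak a}
\def\fc{\mathfrak c}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\ft{\mathfrak t}
\def\fv{\mathfrak v}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cS{\mathcal S}
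\def\cW{\mathcal W}
\def\bc{\mathbf c}
\def\bk{\mathbf k}
\def\bl{\mathbf l}
\def\sub{\subseteq}

\title{Modular finite $W$-algebras in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lie algebra $\g$ of an arbitrary connected reductive group $G$ over an algebraically closed field of characteristic $p>0$. To a nilpotent $\chi\in\g^*$ we attach a finite $W$-algebra, for which we prove a PBW theorem and Skryabin's equivalence. Under the standard hypotheses these are the algebra and the theorems of Goodwin and Topley. We then show, for every $\chi\in\g^*$, that rescaling $\chi$ does not change the isomorphism type of the reduced enveloping algebra $U_\chi(\g)$, and use this to extend the equivalence to all $p$-characters. In particular, $p^{(\dim\g-\dim\g^\chi)/2}$ divides the dimension of every finite dimensional $U_\chi(\g)$-module, for all $G$, $p$ and $\chi$.
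\end{abstract}

\maketitle

\section{Introduction}

In \cite{PrST}, Premet attached a finite $W$-algebra to each nilpotent element of a complex reductive Lie algebra. Its modules are related to those of the Lie algebra by an equivalence of categories, proved by Skryabin in the appendix to that paper. The construction was modelled on one in positive characteristic, which is our subject here.

Fix an algebraically closed field $\kk$ of characteristic $p>0$ and a connected reductive group $G$ over $\kk$, with Lie algebra $\g$. The \emph{standard hypotheses} require that the derived group of $G$ is simply connected, that $p$ is good, and that $\g$ has a non-degenerate invariant symmetric form. Under these hypotheses Goodwin and Topley \cite{GT}, building on \cite{PrST} and \cite{To}, defined a finite $W$-algebra $U(\g,e)$ for each nilpotent $e\in\g$. They showed that it is a filtered deformation of the coordinate ring of a transverse slice $e+\fv$, and that it is free over its $p$-centre. Writing $\chi\in\g^*$ for the form dual to $e$, and $U_{\chi,\fv}(\g)$ for the central quotient of $U(\g)$ given by the slice, they proved that
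\begin{equation}\label{e:GT}
U_{\chi,\fv}(\g)\cong\Mat_{p^d}U(\g,e),\qquad d=\tfrac12\dim G\cdot\chi,
\end{equation}
and deduced a modular Skryabin equivalence \cite[Theorems~9.2 and~9.3]{GT}. As far as we know, later work on these algebras, up to and including \cite{GTW}, retains the standard hypotheses.

The numerical content of \eqref{e:GT} is the Kac--Weisfeiler conjecture \cite{WK}, proved by Premet \cite{PrKW}: under the standard hypotheses $p^d$ divides the dimension of every finite dimensional module for the reduced enveloping algebra $U_\chi(\g)$. Premet and Topley \cite{PT} showed that the bound is attained. For general restricted Lie algebras Premet asked about the exponent
$$
d_\chi:=\tfrac12(\dim\g-\dim\g^\chi),\qquad \g^\chi:=\{x\in\g\mid\chi([x,\g])=0\},
$$
see \cite[\S4.4]{PrKW}; it equals $d$ under the standard hypotheses. Premet and Skryabin \cite{PS} proved divisibility by $p^{d_\chi}$ whenever the nonzero multiples of $\chi$ are conjugate under restricted automorphisms, which covers nilpotent $\chi$. Recently Shi \cite{Sh} answered Premet's question for restricted Lie algebras of dimension less than $p$. One usually passes from nilpotent to general $\chi$ by parabolic induction from the stabilizer of the semisimple part of $\chi$, see \cite{WK} and \cite{FP}. In bad characteristic this stabilizer may lie in no proper parabolic subalgebra; for instance, it can have type $\mathrm A_4+\mathrm A_4$ in $\mathrm E_8$ when $p=5$. We know of no earlier proof of the divisibility that covers all such $\chi$.

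In this paper we remove the standard hypotheses altogether. The exponent $d$ has to be replaced by $d_\chi$, as Remark~\ref{R:G2} shows. With this change, we prove for \emph{every} connected reductive $G$, \emph{every} $p$ and \emph{every} $\chi\in\g^*$ that
\begin{equation}\label{e:main}
U_\chi(\g)\cong\Mat_{p^{d_\chi}}U_\chi(\g,\chi)
\end{equation}
for an algebra $U_\chi(\g,\chi)$ of dimension $p^{\dim\g^\chi}$, and that this decomposition extends over the formal neighbourhood of $\chi$ in a transverse slice. For nilpotent $\chi$ we obtain a filtered $W$-algebra with a PBW theorem, and an isomorphism that specializes to \eqref{e:GT}.

The paper is arranged as follows. Section~\ref{S:prelims} fixes notation.

The $W$-algebra $U(\g,\chi)$ is defined in Section~\ref{S:walgebra}. The definition in \cite{GT} needs a good grading, and in bad characteristic the Dynkin grading can fail to be good. Instead we split a reduced Weyl algebra off a completion of the homogenized enveloping algebra, and take its centralizer. This idea is due to Losev \cite{Lo} in characteristic zero. A Darboux theorem in odd characteristic was proved in the symplectic case by Bezrukavnikov and Kaledin \cite{BK}; our Theorem~\ref{T:darboux} allows degenerate brackets and $p=2$. The PBW theorem and freeness over the $p$-centre follow in Section~\ref{S:PBW}.

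Section~\ref{S:dilation} contains the main new ingredient. Theorem~\ref{T:dilation} says that the dilations of the $p$-centre lift, formally, to automorphisms of $U(\g)$. It implies that
$$
U_{c\chi}(\g)\cong U_\chi(\g)\qquad\text{for all }\chi\in\g^*\text{ and }c\in\kk^\times,
$$
although $c\chi$ and $\chi$ are usually not conjugate. This replaces the reduction to nilpotent $p$-characters. We first construct the lift on the division ring of fractions, by a calculation in a Brauer group, and then remove its poles by a depth argument.

Skryabin's equivalence is proved in Section~\ref{S:skryabin}: Theorem~\ref{T:nilp} treats nilpotent $\chi$, and Theorem~\ref{T:general} treats arbitrary $\chi$. We do not show that modules of dimension exactly $p^{d_\chi}$ always exist.

\section{Preliminaries}\label{S:prelims}

\subsection{Notation for restricted Lie algebras}
Unless a group is mentioned, $\g$ is any finite dimensional restricted Lie algebra over $\kk$. We put $\xi(x):=x^p-x^{[p]}\in U(\g)$ for $x\in\g$. These elements generate the $p$-centre $Z_p(\g)=\kk[(\g^*)^{(1)}]$, over which $U(\g)$ is free of rank $p^{\dim\g}$.

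For a commutative $\kk$-algebra $C$, a homomorphism $Z_p(\g)\to C$ amounts to a $p$-semilinear map $y:\g\to C$. We write
$$
U[y]:=U(\g)\otimes_{Z_p(\g)}C
$$
for the corresponding $C$-algebra, in which $\xi(x)=y(x)$. Thus $U_\chi(\g)=U[\chi^p]$, where $\chi^p(x):=\chi(x)^p$. If $C$ is a field, then $U[y]$ is a Frobenius algebra, see \cite[\S1]{FP}. A monomial is called \emph{restricted} if all of its exponents are less than $p$.

\subsection{Slices}\label{ss:slices}
Fix $\chi\in\g^*$, write $d=d_\chi$ from now on, and put $\bar x:=x-\chi(x)$ for $x\in\g$. Choose a basis $x_1,\dots,x_r$ of $\g^\chi$ and a complement $\fa$ to $\g^\chi$ in $\g$. The \emph{slice}
$$
\cS:=\{\eta\in\g^*\mid \eta|_\fa=\chi|_\fa\}
$$
is transverse to $\g\cdot\chi$ at $\chi$. We have $\kk[\cS]=\kk[\bar x_1,\dots,\bar x_r]$, and $\kk[\cS^{(1)}]=\kk[z_1,\dots,z_r]$ with $z_j=\xi(x_j)-\chi(x_j)^p$.

Choose a basis $a_1,b_1,\dots,a_d,b_d$ of $\fa$ with $\chi([a_i,b_j])=\delta_{ij}$ and $\chi([a_i,a_j])=\chi([b_i,b_j])=0$. If $p=2$, then $x\mapsto\chi(x^{[2]})$ is a quadratic form with polarization $\chi([\cdot\,,\cdot])$. It is hyperbolic on $\fa$, so we may and do also require that
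\begin{equation}\label{e:hyp}
\chi(a_i^{[2]})=\chi(b_i^{[2]})=0 .
\end{equation}

\subsection{Gradings and nilpotent forms}\label{ss:gradings}
We call $\chi$ \emph{homogeneous} if we are given a Lie algebra grading $\g=\bigoplus_{j\in\Z}\g(j)$ with $\g(j)^{[p]}\sub\g(pj)$, and an integer $m>0$ with $\chi(\g(j))=0$ for $j\ne-m$. In that case we take $\fa$ to be graded and all the basis vectors above to be homogeneous. This is compatible with \eqref{e:hyp}, which is automatic outside degree $-m/2$. The \emph{Kazhdan degree} of $x\in\g(j)$, and of $\bar x$, is $j+m$.

Suppose that $\g=\Lie G$ with $G$ connected reductive, and that $\chi$ is \emph{nilpotent}, meaning that it vanishes on a Borel subalgebra. Then $\chi$ is homogeneous for a suitable grading. Indeed, there are finitely many nilpotent coadjoint orbits in every characteristic; the last cases were settled in \cite{Xu}. So if $\chi\ne0$, the stabilizer of the line $\kk\chi$ acts on it by a character with infinite image. Hence there is a cocharacter $\gamma$ of $G$ with $\gamma(c)\cdot\chi=c^m\chi$ and $m>0$, and $\gamma$ defines the grading. For $\chi=0$ we can take the trivial grading.

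\section{Modular $W$-algebras}\label{S:walgebra}

\subsection{The algebra $\cA$}
Consider the $\kk[\hbar]$-algebra generated by $\g$ subject to $xy-yx=\hbar[x,y]$. The elements $\bar x^p-\hbar^{p-1}x^{[p]}$ are central, and we factor out those with $x\in\fa$. The quotient has a basis of monomials
\begin{equation}\label{e:monomials}
\hbar^j\,\bar x^{\bc}\,\bar a^{\bk}\,\bar b^{\bl},\qquad j\ge0,\quad \bc\in\Z_{\ge0}^r,\quad \bk,\bl\in\{0,\dots,p-1\}^d .
\end{equation}
Define the \emph{order} of such a monomial to be $2j+|\bc|+|\bk|+|\bl|$. Straightening a product does not lower order, since $2(p-1)\ge p$. So the formal series in these monomials form an algebra $\cA$, which is complete for the multiplicative filtration by the subspaces $\cA_{\ge n}$ of series of order at least $n$.

In $\cA$ we write $z_j:=\bar x_j^p-\hbar^{p-1}x_j^{[p]}$, and we put $C:=\kk[[\hbar,z_1,\dots,z_r]]$. The filtration defines the same topology as the maximal ideal of $C$. Therefore $\cA$ is free over $C$ on the restricted monomials in the $\bar x_j,\bar a_i,\bar b_i$. Modulo the maximal ideal of $C$ it is the truncated polynomial algebra in these elements.

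The algebra $\cA/\hbar\cA$ is commutative, so we can define $\{u,v\}:=\hbar^{-1}(uv-vu)$. From \eqref{e:monomials} we see that $\hbar u\in\cA_{\ge n+2}$ implies $u\in\cA_{\ge n}$, and so
$$
\{\cA_{\ge n},\cA_{\ge n'}\}\sub\cA_{\ge n+n'-2}.
$$
Let $I$ be the ideal generated by $\hbar$ and the $\bar a_i,\bar b_i$. It is closed, and $\cA/I=\kk[[\bar x_1,\dots,\bar x_r]]$. The argument for the next lemma is from \cite[Lemma~1.3]{BK}.

\begin{Lemma}\label{L:frob}
If $u\in I$, then $u^p\in\hbar^{p-1}\cA$.
\end{Lemma}

\begin{proof}
This holds for the generators of $I$, so it suffices to show that $u\mapsto u^p$ is a ring endomorphism of $\cA/\hbar^{p-1}\cA$. For $p=2$ this ring is commutative. For $p>2$ the map is additive by Jacobson's formula, has central image, and kills commutators. Applying it to $(u+v)^2=u^2+v^2+2uv-(uv-vu)$ gives $2u^pv^p=2(uv)^p$.
\end{proof}

For $u\in I$ we write $u^{\langle p\rangle}:=\hbar^{1-p}u^p$. If $\chi$ is homogeneous, we give $\hbar$ Kazhdan degree $m$. The defining relations are then homogeneous, and we call an element of $\cA$ \emph{homogeneous} if all of its monomials have the same Kazhdan degree.

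\subsection{Darboux elements}

\begin{Lemma}\label{L:pair}
Let $a,b\in I$ be congruent to $\bar a_i,\bar b_i$ modulo $\cA_{\ge2}$. There are $X,Y\in I$, satisfying the same congruences, such that
$$
\{X,Y\}=1,\qquad X^p=Y^p=0,
$$
and such that $X$ and $Y$ commute with everything that commutes with $a$ and $b$. If $\chi$, $a$ and $b$ are homogeneous, then so are $X$ and $Y$.
\end{Lemma}

\begin{proof}
If $u\in I$ is congruent to $\bar a_i$ or $\bar b_i$ modulo $\cA_{\ge2}$, then
\begin{equation}\label{e:start}
u^{\langle p\rangle}\in\cA_{\ge n}\quad\text{for some }n\ge0\text{ with }n+p\ge3 .
\end{equation}
For $p>2$ take $n=0$, and for $p=2$ take $n=1$ and use \eqref{e:hyp}.

Let $X\in I$ be congruent to $\bar a_i$, and put $\partial:=\{X,\cdot\}$. Then $\partial b\equiv1$ modulo $\cA_{\ge1}$. Since $(p-1)!=-1$, the Leibniz rule gives
\begin{equation}\label{e:leibniz}
\partial^{p-1}(b^{p-1})\equiv-1 \bmod\cA_{\ge1},\qquad
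\partial^{p-2}(b^{p-1})\equiv-b \bmod\cA_{\ge2}.
\end{equation}
The second element lies in $I$, as each of its terms has an undifferentiated factor $b$.

We first arrange that $X^p=0$, starting from $X=a$. Suppose that $u:=X^{\langle p\rangle}\in\cA_{\ge n}$ with $n+p\ge3$, and put $f:=b^{p-1}u\in I\cap\cA_{\ge n+p-1}$. The element $u$ commutes with $X$. So the part of $(X+f)^p$ that is linear in $f$ is
$$
(\ad X)^{p-1}f=\hbar^{p-1}\partial^{p-1}(b^{p-1})\,u .
$$
By \eqref{e:leibniz} this cancels $X^p=\hbar^{p-1}u$ modulo $\cA_{\ge 2(p-1)+n+1}$. A term with $j\ge2$ factors $f$ has order at least $j(n+p-2)+p\ge2(p-1)+n+1$. Hence $(X+f)^{\langle p\rangle}\in\cA_{\ge n+1}$. Iterating and passing to the limit, we obtain $X$ with $X^p=0$.

Now $\partial^p=0$, so $v:=\partial^{p-1}(b^{p-1})$ is a unit with $\partial v=0$. The element $Y':=\partial^{p-2}(b^{p-1})v^{-1}$ lies in $I$, is congruent to $b$ modulo $\cA_{\ge2}$, and satisfies $\{X,Y'\}=1$. Therefore $w:=(Y')^{\langle p\rangle}$ commutes with $X$ and $Y'$. Put $Y:=Y'+X^{p-1}w$. Then $\{X,Y\}=1$, and $Y\equiv Y'$ modulo $\cA_{\ge2}$ by \eqref{e:start}. The elements $(\ad Y')^j(X^{p-1}w)$ commute with one another, so Jacobson's formula gives
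$$
Y^p=(Y')^p+(X^{p-1}w)^p+(\ad Y')^{p-1}(X^{p-1})\,w=\hbar^{p-1}w+0-\hbar^{p-1}w=0 .
$$

We have built $X$ and $Y$ from $a$ and $b$ using sums, products, division by $\hbar$, inversion and limits. This gives the assertion about commuting elements. In the homogeneous case the degrees of $a$ and $b$ add up to $m$, so each correction has the degree of the element being corrected, and $v$ has degree $0$.
\end{proof}

\begin{Theorem}\label{T:darboux}
There are $X_i,Y_i\in I$ for $1\le i\le d$, and $\Theta_j\in\bar x_j+I$ for $1\le j\le r$, congruent to $\bar a_i,\bar b_i,\bar x_j$ modulo $\cA_{\ge2}$ and homogeneous if $\chi$ is, with the following properties.
\begin{enumerate}
\item[(i)] We have $\{X_i,Y_j\}=\delta_{ij}$, $\{X_i,X_j\}=\{Y_i,Y_j\}=0$ and $X_i^p=Y_i^p=0$. Each $\Theta_j$ commutes with all $X_i,Y_i$.
\item[(ii)] The restricted monomials $\Theta^\bc X^\bk Y^\bl$ form a $C$-basis of $\cA$.
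\item[(iii)] The restricted monomials $\Theta^\bc$ form a $C$-basis of the centralizer $\cW$ of the $X_i,Y_i$. The map $\cW/\hbar\cW\to\cA/I=\kk[[\bar x_1,\dots,\bar x_r]]$ is an isomorphism.
\end{enumerate}
\end{Theorem}

\begin{proof}
Start with the list of all $\bar a_i,\bar b_i,\bar x_j$, and use Lemma~\ref{L:pair} to replace the first pair by $X,Y$. The derivations $\partial_X:=\{\cdot\,,Y\}$ and $\partial_Y:=\{X,\cdot\}$ commute and have $p$th power zero. Replace every other member $u$ of the list by
$$
\pi(u):=\sum_{k,l=0}^{p-1}\frac{(-X)^k(-Y)^l}{k!\,l!}\,\partial_X^k\partial_Y^l(u).
$$
The sums $\partial_X\pi(u)$ and $\partial_Y\pi(u)$ telescope to zero, so $\pi(u)$ commutes with $X$ and $Y$. Our choice of basis ensures that $\partial_Xu,\partial_Yu\in\cA_{\ge1}$, and so $\pi(u)-u\in I\cap\cA_{\ge2}$. Now repeat with the next pair. Commutation with the earlier pairs is preserved at each stage, and after $d$ stages we have (i).

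Modulo the maximal ideal of $C$, the new elements generate the truncated polynomial algebra and have $p$th power zero. So their restricted monomials span it, and (ii) follows from Nakayama's lemma and a count of ranks.

On the basis in (ii), the derivations $\{\cdot\,,Y_i\}$ and $\{X_i,\cdot\}$ act as partial derivatives. Their common kernel is therefore spanned by the $\Theta^\bc$. Finally, the map in (iii) sends $\Theta_j$ to $\bar x_j$ and $z_j$ to $\bar x_j^p$, so it takes a $\kk[[z_1,\dots,z_r]]$-basis to a basis.
\end{proof}

Once $\hbar$ is inverted, the $X_i,Y_i$ generate a reduced Weyl algebra, which is a matrix algebra of degree $p^d$. So (ii) and (iii) give
\begin{equation}\label{e:matrix}
\cA[\hbar^{-1}]\cong\Mat_{p^d}\cW[\hbar^{-1}].
\end{equation}

\subsection{The definition of the finite $W$-algebra}
Suppose that $\chi$ is homogeneous. Write $\cA^\circ$, $\cW^\circ$ and $C^\circ$ for the graded subalgebras of $\cA$, $\cW$ and $C$ consisting of finite sums of homogeneous elements.

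\begin{Definition}\label{D:walgebra}
The \emph{finite $W$-algebra} associated to $\chi$, and its \emph{$p$-centre}, are
$$
U(\g,\chi):=\cW^\circ/(\hbar-1),\qquad Z_p(\g,\chi):=C^\circ/(\hbar-1).
$$
We also put $U_{\chi,\cS}(\g):=\cA^\circ/(\hbar-1)$. The \emph{Kazhdan filtration} on these algebras is the one induced by the grading.
\end{Definition}

Explicitly, $Z_p(\g,\chi)$ is the ring of power series in $z_1,\dots,z_r$ whose monomials have Kazhdan degree bounded above. Here $\deg z_j=p\deg\bar x_j$. Taking homogeneous components shows that every homogeneous $C$-basis of $\cA$ or $\cW$ is a $C^\circ$-basis of $\cA^\circ$ or $\cW^\circ$. In particular,
$$
U_{\chi,\cS}(\g)=U(\g)\otimes_{Z_p(\g)}Z_p(\g,\chi).
$$
We keep the names $X_i,Y_i,\Theta_j$ for the images of these elements in $U_{\chi,\cS}(\g)$.

\section{The PBW theorem for $U(\g,\chi)$}\label{S:PBW}

We continue to assume that $\chi$ is homogeneous. Let $\kk[\cS]^\circ$ be the graded ring of finite sums of homogeneous elements of $\kk[[\bar x_1,\dots,\bar x_r]]$.

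\begin{Theorem}\label{T:PBW}
$ $
\begin{enumerate}
\item[(i)] There is an isomorphism $\gr U(\g,\chi)\cong\kk[\cS]^\circ$, taking the symbol of $\Theta_j$ to $\bar x_j$.
\item[(ii)] $U(\g,\chi)$ is free of rank $p^{\dim\g^\chi}$ over $Z_p(\g,\chi)$, on the restricted monomials $\Theta^\bc$.
\item[(iii)] If $\g^\chi\sub\bigoplus_{j>-m}\g(j)$, then $\kk[\cS]^\circ=\kk[\cS]$ and $Z_p(\g,\chi)=\kk[\cS^{(1)}]$, and the monomials $\Theta^\bc$ with $\bc\in\Z_{\ge0}^r$ form a $\kk$-basis of $U(\g,\chi)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The element $\hbar$ is central, homogeneous of positive degree and not a zero divisor. Hence $\gr U(\g,\chi)=\cW^\circ/\hbar\cW^\circ$, and (i) and (ii) follow from Theorem~\ref{T:darboux}(iii). In the situation of (iii), all of $\hbar,\bar x_j,z_j$ have positive degree. So homogeneous series in them are polynomials and the filtration is non-negative, and the claim about the basis follows from (i).
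\end{proof}

In general, let $\cS^+\sub\cS$ be defined by the vanishing of those $\bar x_j$ that have degree at most $0$. Setting the corresponding $z_j$ to zero gives a surjection $Z_p(\g,\chi)\to\kk[(\cS^+)^{(1)}]$. Thus $U(\g,\chi)$ has a central reduction of dimension $p^{\dim\g^\chi}$ at every point of $\cS^+$, while in the remaining directions of the slice it is a formal object.

\section{Dilations of the $p$-centre}\label{S:dilation}

Let $s$ be an indeterminate. Put $t:=1+s^2$ and $R:=Z_p(\g)$, and let $K$ be the fraction field of $R[[s]]$. Viewing $\xi$ as a map $\g\to R[[s]]$, we have two $R[[s]]$-algebras
$$
A:=U[\xi]=U(\g)[[s]],\qquad A':=U[t\xi],
$$
both equal to $U(\g)$ modulo $s$. The natural map $U(\g)\to A'$ extends to a ring isomorphism $A\to A'$, which is semilinear for the automorphism $\xi(x)\mapsto t\xi(x)$ of $R[[s]]$. We shall prove that for reductive groups there is also an $R[[s]]$-linear isomorphism.

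\subsection{Reduction to the generic fibre}
In this subsection $\g$ is arbitrary. As $A$ is a domain, $D:=A\otimes_{R[[s]]}K$ is a division algebra. The first lemma is a variant of Chamarie's theorem \cite{Ch} that $U(\g)$ is a maximal order.

\begin{Lemma}\label{L:maximal}
If $B$ is a subring of $D$ that contains $A$ and is finitely generated as an $R[[s]]$-module, then $B=A$.
\end{Lemma}

\begin{proof}
For a nonzero $a\in A$ with lowest term $s^ja_j$, put $\init(a):=s^j\gr a_j\in S(\g)[s]$, using the PBW filtration. This map is multiplicative. Choose a nonzero $c\in R[[s]]$ with $cB\sub A$, and suppose that $c^{-1}a\in B\setminus A$. The submodule $cA$ is $s$-adically closed. So we may choose $a$ in its coset modulo $cA$ with $j$ maximal, and subject to this with $\deg a_j$ minimal.

For all $n$ we have $a^n\in c^{n-1}A$, so $\init(c)^{n-1}$ divides $\init(a)^n$. By unique factorization $\init(a)=\init(c)\init(a')$ for some $a'\in A$. Then $a-ca'$ contradicts the choice of $a$.
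\end{proof}

The depth argument in the next proof is of a kind that goes back to Auslander and Goldman \cite{AG}; see also \cite{Da}.

\begin{Proposition}\label{P:rigid}
Suppose that $A'\otimes K\cong A\otimes K$ as $K$-algebras. Then there is an isomorphism of $R[[s]]$-algebras $A'\cong A$ that is the identity modulo $s$.
\end{Proposition}

\begin{proof}
Identify $A'\otimes K$ with $D$, and let $M\sub D$ be the reflexive hull of the $R[[s]]$-lattice $A'A$. This is an $(A',A)$-bimodule. Lemma~\ref{L:maximal} also applies to $A'$, so the endomorphism ring of the right $A$-module $M$ is
$$
\End_A(M)=\{u\in D\mid uM\sub M\}=A'.
$$

We claim that $\cE:=\Ext^1_A(M,M)$ is zero. If not, localize at a minimal prime $\fp$ of its support in the regular ring $R[[s]]$, so that $\cE$ has finite length.

Suppose that $\fp$ has height at most $2$. Then the reflexive module $M$ is free over the base. The ring $A$ has finite global dimension \cite[\S7.5]{MR}, and a finite projective resolution of $M$ stays exact modulo $\fp$. So $M/\fp M$ has finite projective dimension over the Frobenius algebra $A/\fp A$, and is therefore projective. It follows that $M$ is projective over $A$, a contradiction.

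Suppose that $\fp$ has height at least $3$. A surjection $A^n\to M$ with kernel $M'$ gives an exact sequence
$$
0\to A'\to M^n\to\Hom_A(M',M)\to\cE\to0 .
$$
The first three terms have depth at least $3$, $2$ and $1$, being respectively free, reflexive and torsion-free. By the depth lemma $\cE$ has positive depth, which is again a contradiction. This proves the claim, and we return to the unlocalized rings.

Let $u$ be another indeterminate. Let $M_1$ and $M_2$ be the $U(\g)[[s,u]]$-modules obtained from $M$ by extension of scalars along $s\mapsto s$ and $s\mapsto s+u$. Both are $u$-adically complete, have no $u$-torsion, and equal $M$ modulo $u$. We have $\Ext^1_{U(\g)[[s,u]]}(M_1,M)=\cE=0$. So the identity of $M$ lifts, one power of $u$ at a time, to a map $M_1\to M_2$, which must be an isomorphism. Setting $s=0$ and renaming $u$ as $s$, we get
$$
M\cong M_0\otimes_RR[[s]],\qquad M_0:=M/sM .
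$$
By flat base change, $A'\cong\End_{U(\g)}(M_0)\otimes_RR[[s]]$. Reducing this modulo $s$ identifies $\End_{U(\g)}(M_0)$ with $U(\g)$, and the proposition follows.
\end{proof}

\subsection{Baby Verma modules}\label{ss:verma}
In this subsection and the next, $\g=\Lie G$ for a connected reductive group $G$ whose derived group is simply connected. There is no condition on $p$.

Let $T$ be a maximal torus with Lie algebra $\ft$, normalizer $N$ and Weyl group $W$. Let $\Phi\supseteq\Phi^+$ be the roots and positive roots, let $\ell:=|\Phi^+|$, and write $\g=\fn^-\oplus\ft\oplus\fn$. Choose root vectors with $[e_\beta,e_{-\beta}]=h_\beta:=d\beta^\vee(1)$. Our assumption on $G$ ensures that $h_\beta\ne0$, and that there is $\rho\in X^*(T)$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple $\alpha$. The sign $\doteq$ means equality up to a factor in $\kk^\times$, and
$$
\mu(x):=1-x^{p-1}.
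$$

Let $\lambda$ be a linear map from $\ft$ to a commutative $\kk$-algebra $\Lambda$, and put $\lambda_\beta:=\lambda(h_\beta)$. Let $\wp\lambda:\g\to\Lambda$ be the $p$-semilinear map that vanishes on the root spaces and sends $h\in\ft$ to $\lambda(h)^p-\lambda(h^{[p]})$. The \emph{baby Verma module} $Z(\lambda)$ is the $U[\wp\lambda]$-module induced from a vector $v$ of $\ft$-weight $\lambda-d\rho$ killed by $\fn$. It is free of rank $p^\ell$ over $\Lambda$. We grade it by $X^*(T)$, with $v$ in degree $(p-1)\rho$. Then $\ft$ acts in degree $\nu$ by $\lambda+d\nu$, and the formal character is that of the Steinberg module, so it is $W$-invariant. For $w\in W$ put
$$
\Phi_w:=\Phi^+\cap w(-\Phi^+),\qquad v_w:=\prod_{\beta\in\Phi_w}e_{-\beta}^{p-1}\cdot v ,
$$
with the factors in any fixed order.

\begin{Lemma}\label{L:verma}
Let $w\in W$ and let $\alpha$ be a simple root.
\begin{enumerate}
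\item[(i)] The vector $v_w$ is a basis of the component of degree $(p-1)w\rho$, and is killed by $e_\beta$ for $\beta\in w\Phi^+$.
\item[(ii)] We have $e_{-w\alpha}^{p-1}v_w\doteq v_{ws_\alpha}$ if $w\alpha>0$, and $e_{-w\alpha}^{p-1}v_w\doteq\mu(\lambda_{w\alpha})v_{ws_\alpha}$ if $w\alpha<0$.
\item[(iii)] If all $\mu(\lambda_\beta)$ are invertible, then each $v_w$ generates $Z(\lambda)$, and $U[\wp\lambda]$ maps onto $\End_\Lambda Z(\lambda)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The vector $v_w$ belongs to a PBW basis and has the stated degree, so (i) follows from the $W$-invariance of the character. In particular, the order of the factors only affects $v_w$ by a nonzero constant. If $w\alpha>0$, then $\Phi_{ws_\alpha}=\Phi_w\cup\{w\alpha\}$, which gives the first case of (ii).

If $\beta:=-w\alpha>0$, then $v_w\doteq e_{-\beta}^{p-1}v_{ws_\alpha}$ by the first case. The vector $v_{ws_\alpha}$ is killed by $e_\beta$ and has $h_\beta$-weight $\lambda_\beta-1$. So $e_\beta^{p-1}e_{-\beta}^{p-1}$ multiplies it by $(p-1)!\prod_{j=1}^{p-1}(\lambda_\beta-j)=\mu(\lambda_\beta)$. As $\mu$ is even, this proves the second case.

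The first part of (iii) follows from (ii). For the second we may assume that $\Lambda$ is an algebraically closed field. Now $Z(\lambda)$ is free of rank one over the local Frobenius algebra $U_0(\fn^-)$, and its socle is spanned by $v_{w_0}$, where $w_0$ is the longest element. Every nonzero submodule thus contains the generator $v_{w_0}$, so $Z(\lambda)$ is simple.
\end{proof}

We apply this over particular rings. From now on $\lambda:\ft\to S(\ft)$ is the inclusion, $y:=\wp\lambda$, and $\Lambda_0\sub S(\ft)$ is the polynomial algebra generated by the values of $y$. Put
$$
\Delta:=\prod_{\beta\in\Phi}y(h_\beta),\qquad
\Lambda:=\Lambda_0[[s]][\Delta^{-1}],\qquad
\Lambda_1:=S(\ft)[[s]][\Delta^{-1}].
$$
Then $\Lambda_1$ is free and \'etale of degree $p^{\dim\ft}$ over $\Lambda$, and $W$ acts on both rings. Define a $W$-equivariant linear map $\delta:\ft\to s\Lambda_0[[s]]$ by
$$
\delta(h):=-\sum_{j\ge0}\bigl(s^2y(h)\bigr)^{p^j}\qquad\text{for }h\in\ft\text{ with }h^{[p]}=h .
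$$
We have $\wp\delta=s^2y$ and $\wp(\lambda+\delta)=ty$. Since $x\mu(x)=x-x^p$, Lemma~\ref{L:verma}(iii) applies to $\lambda$ and $\lambda+\delta$ over $\Lambda_1$. It also applies to $\delta$ over $\Lambda_0[[s]]$.

The next lemma is the reason for taking $t$ to be $1+s^2$ rather than $1+s$.

\begin{Lemma}\label{L:sqrt}
There are units $\theta_\beta\in\Lambda_1$, for $\beta\in\Phi$, with $\theta_{-\beta}=\theta_\beta$, $w(\theta_\beta)=\theta_{w\beta}$ and
$$
\theta_\beta^2=\frac{\mu(\lambda_\beta+\delta_\beta)}{\mu(\lambda_\beta)\,\mu(\delta_\beta)} .
$$
\end{Lemma}

\begin{proof}
Write $x=\lambda_\beta$. Then $\delta_\beta\in sx\,\kk[x][[s]]$ is an odd function of $x$, given by a series that does not depend on $\beta$. As $(x+\delta_\beta)\mu(x+\delta_\beta)=tx\mu(x)$, the right hand side equals
$$
\frac{t}{(1+\delta_\beta/x)(1-\delta_\beta^{p-1})}\in1+s\,\kk[x][[s]],
$$
and is even in $x$. If $p$ is odd, take its unique square root in $1+s\,\kk[x][[s]]$. If $p=2$, then $t=(1+s)^2$, and the relation $\delta_\beta^2+\delta_\beta=s^2(x^2+x)$ gives
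$$
(1+\delta_\beta/x)(1+\delta_\beta)=1+\delta_\beta+s^2(x+1)=(1+\delta_\beta+s+sx)^2 .\qedhere
$$
\end{proof}

\subsection{The generic fibre}
Let $G_1$ be the Frobenius kernel of $G$, and consider the subgroup scheme $H:=G_1N$. It acts on $\Lambda$ and $\Lambda_1$ through $H/G_1T=W$. Together with the adjoint action, this gives an action of $H$ on the $\Lambda$-algebra $U[ay]$ for each $a\in\kk[[s]]$. Put
$$
E:=Z(\lambda+\delta)\otimes Z(\lambda)^*\otimes Z(\delta)^*,
$$
with tensor products and duals taken over $\Lambda_1$.

\begin{Lemma}\label{L:equivariant}
$ $
\begin{enumerate}
\item[(i)] The module structures give maps of $\Lambda$-algebras
$$
U[y]\xrightarrow{\sim}\End_{\Lambda_1}Z(\lambda),\qquad
U[ty]\xrightarrow{\sim}\End_{\Lambda_1}Z(\lambda+\delta),\qquad
U[s^2y]\twoheadrightarrow\End_\Lambda Z(\delta).
$$
The targets inherit actions of $H$, which extend the given actions on their centres.
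\item[(ii)] For some $n$ prime to $p$, the resulting action of $H$ on $\End_{\Lambda_1}(E^{\otimes n})$ is induced by a semilinear action of $H$ on $E^{\otimes n}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The third map is surjective by Lemma~\ref{L:verma}(iii). At a geometric point of $\Lambda$, each of the first two maps is the action on a sum of $p^{\dim\ft}$ simple baby Verma modules. These are pairwise non-isomorphic, because their $\fn^-$-coinvariants have distinct weights. So both maps are surjective, and they are bijective since $\dim\g=2\ell+\dim\ft$.

Choose representatives $\dot w\in N(\kk)$ for the elements $w\in W$. By Lemma~\ref{L:verma}, each of the three modules has a $w$-semilinear bijection $\phi_w$ with
$$
\phi_w(uv)=(\dot w\cdot u)\,v_w\qquad(u\in U(\g)).
$$
It maps degree $\nu$ to degree $w\nu$. On the endomorphism algebras $\dot w$ acts by conjugation with $\phi_w$, the torus $T$ acts through the grading, and $G_1$ acts through commutators with $\g$. This proves (i).

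The $p$-characters of the factors of $E$ cancel, and $\ft$ acts in degree $\nu$ of $E$ by $d\nu$. So $E$ is a $G_1T$-module, see \cite[II.9]{Ja}. It remains to deal with $W$.

Put $\tau(w,w'):=\dot w\dot w'\dot x^{-1}\in T$, where $x=ww'$, and let it act through the grading. Let $\alpha$ be simple. On each of the three modules, $\phi_w\phi_{s_\alpha}$ and $\tau(w,s_\alpha)\phi_{ws_\alpha}$ intertwine the same automorphism, so they can be compared by evaluating at $v$. We have $\phi_w\phi_{s_\alpha}(v)\doteq e_{-w\alpha}^{p-1}v_w$. Hence, by Lemmas~\ref{L:verma}(ii) and~\ref{L:sqrt}, the induced operators on $E$ satisfy
$$
\phi_w\phi_{s_\alpha}\doteq
\begin{cases}
\tau(w,s_\alpha)\,\phi_{ws_\alpha}&\text{if }w\alpha>0,\\
\theta_{w\alpha}^2\,\tau(w,s_\alpha)\,\phi_{ws_\alpha}&\text{if }w\alpha<0.
\end{cases}
$$
Normalize them by putting $\psi_w:=\bigl(\prod_{\beta\in\Phi_w}\theta_\beta^{-1}\bigr)\phi_w$. In the first case $\Phi_{ws_\alpha}=\Phi_w\cup\{w\alpha\}$, and in the second $\Phi_w=\Phi_{ws_\alpha}\cup\{-w\alpha\}$. So in both cases $\psi_w\psi_{s_\alpha}\doteq\tau(w,s_\alpha)\psi_{ws_\alpha}$. Induction on the length of $w'$ gives
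$$
\psi_w\psi_{w'}=c(w,w')\,\tau(w,w')\,\psi_{ww'}
$$
for a $2$-cocycle $c$ on $W$ with values in $\kk^\times$.

The $p$th power map is an automorphism of $\kk^\times$, so $H^2(W,\kk^\times)$ is killed by the $p'$-part $n$ of $|W|$. After rescaling by constants, the operators $\psi_w^{\otimes n}$ therefore extend the action of $G_1T$ on $E^{\otimes n}$ to $H$.
\end{proof}

We now descend to $K$. The use of the Steinberg module to split an Azumaya algebra is borrowed from \cite{BMR}.

\begin{Proposition}\label{P:generic}
The $K$-algebras $A\otimes K$ and $A'\otimes K$ are isomorphic.
\end{Proposition}

\begin{proof}
Let $\ft^*_{\mathrm{reg}}\sub\g^*$ be the set of forms that vanish on the root spaces and on no $h_\beta$. For $\zeta\in\ft^*_{\mathrm{reg}}$ we have $\g^\zeta=\ft$. Hence $\g\cdot\zeta$ is the annihilator of $\ft$, and the identity component of $G^\zeta$ is $T$. It follows that $G\times^N\ft^*_{\mathrm{reg}}\to\g^*$ is \'etale and injective, and so it is an open immersion. Applying the Frobenius twist, we see that
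$$
G\times(\ft^*_{\mathrm{reg}})^{(1)}\to(\g^*)^{(1)}
$$
is an $H$-torsor over a dense open set. Its coordinate ring $O=\kk[G]\otimes\Lambda_0[\Delta^{-1}]$ is thus a flat $R$-algebra.

The elements of $\Lambda_0$ are integral over $R$. Indeed, they are pulled back from the Frobenius twist of $G\times^B(\g/\fn)^*$, where $B$ is the Borel subgroup for $\Phi^+$, and this variety is proper over $\g^*$. Now $O':=O\otimes_RR[[s]]$ consists of the series in $O[[s]]$ whose coefficients lie in a finitely generated $R$-submodule. So there is an $H$-equivariant inclusion $\Lambda\sub O'$.

The spectrum of $O_K:=O\otimes_RK$ is an $H$-torsor over $K$. For an $H$-equivariant $\Lambda$-module $M$ put $M^\flat:=(O_K\otimes_\Lambda M)^H$. By faithfully flat descent $O_K\otimes_KM^\flat=O_K\otimes_\Lambda M$, so $\flat$ is compatible with tensor products and duals of projective modules. If $g\in G(O)$ is the tautological point, then $u\mapsto g^{-1}\cdot u$ gives an isomorphism
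$$
U[a\xi]\otimes K\cong U[ay]^\flat\qquad(a\in\kk[[s]]).
$$
By Lemma~\ref{L:equivariant}(i), the algebras $D=A\otimes K$ and $D':=A'\otimes K$ are Azumaya of degree $p^\ell$ over the same centre $K_1:=\Lambda_1^\flat$. This is a field, since $D$ is a division algebra. Similarly $\Sigma:=(\End_\Lambda Z(\delta))^\flat$ is a central simple $K$-algebra of degree $p^\ell$, and it is a quotient of $U[s^2\xi]\otimes K$. Lemma~\ref{L:equivariant}(ii) gives
$$
(D'\otimes_{K_1}D^{\op}\otimes_K\Sigma^{\op})^{\otimes n}\cong\End_{K_1}\bigl((E^{\otimes n})^\flat\bigr).
$$
The algebra in parentheses has degree a power of $p$, and $n$ is prime to $p$. Therefore $[D']=[D]+[\Sigma\otimes_KK_1]$ in the Brauer group of $K_1$. As $D$ and $D'$ have the same degree, it remains to show that $\Sigma$ is split.

Modulo $s$, the algebra $U[s^2\xi]$ is $U_0(\g)\otimes R$. The Steinberg module $Z(0)$ is simple and projective \cite[II.10.2]{Ja}, so it gives a block $\Mat_{p^\ell}(\kk)$ of $U_0(\g)$. By $s$-adic completeness, its block idempotent lifts to a central idempotent $\varepsilon$ of $U[s^2\xi]$. Its matrix units lift too, so $\varepsilon U[s^2\xi]\cong\Mat_{p^\ell}(R[[s]])$.

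The map $u\mapsto g^{-1}\cdot u$ defines an action of $U[s^2\xi]$ on the free $O'$-module $O'\otimes_\Lambda Z(\delta)$. Modulo $s$ this is the twist of $Z(0)$ by $g$. The connected group $G$ fixes the central idempotents of $U_0(\g)$, so $\varepsilon$ acts as the identity modulo $s$. As $O'$ is flat over $R[[s]]$, the image of $\varepsilon$ in $\Sigma$ is nonzero, and so it equals $1$. Thus $\Sigma\cong\Mat_{p^\ell}(K)$.
\end{proof}

\subsection{The dilation theorem}
We can now drop the assumption on the derived group.

\begin{Theorem}\label{T:dilation}
Let $\g$ be the Lie algebra of any connected reductive group $G$ over $\kk$. There is a $\kk[[s]]$-algebra automorphism $\Psi$ of $U(\g)[[s]]$, equal to the identity modulo $s$, such that
$$
\Psi(x^p-x^{[p]})=(1+s^2)(x^p-x^{[p]})\qquad\text{for all }x\in\g .
$$
\end{Theorem}

\begin{proof}
If the derived group is simply connected, compose the natural map $A\to A'$ with the isomorphism provided by Propositions~\ref{P:generic} and~\ref{P:rigid}.

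In general, $G$ is the quotient by a central torus of a connected reductive group $\tilde G$ with simply connected derived group. Then $\g=\tilde\g/\fc$, where $\fc$ is the Lie algebra of this torus. The automorphism for $\tilde\g$ descends to $U(\tilde\g)[[s]]/(\xi(\fc))$. This algebra contains $U_0(\fc)$, which is a product of copies of $\kk$, in its centre, and $U(\g)[[s]]$ is the direct factor in which $\fc$ is zero. An automorphism that is trivial modulo $s$ fixes all central idempotents, so it preserves this factor.
\end{proof}

\begin{Corollary}\label{C:scale}
Let $\chi\in\g^*$, let $\Omega\supseteq\kk$ be an algebraically closed field, and let $c\in\Omega^\times$. Then $U[c\chi^p]\cong U_\chi(\g)\otimes\Omega$. In particular, $U_{c\chi}(\g)\cong U_\chi(\g)$ for all $c\in\kk^\times$.
\end{Corollary}

\begin{proof}
The algebras $U[c\chi^p]$ form a family over the affine line. The locus where the geometric fibre is isomorphic to $U_\chi(\g)$ is constructible. Theorem~\ref{T:dilation} gives $U[t\chi^p]\cong U_\chi(\g)[[s]]$, and $t$ is transcendental over $\kk$. So this locus contains the generic point, and hence all but finitely many closed points. The same applies with any nonzero multiple of $\chi$ in place of $\chi$. Thus every fibre over a point of $\kk^\times$ is isomorphic to almost all the others, and the result follows.
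\end{proof}

\section{Skryabin's equivalence}\label{S:skryabin}

\subsection{Nilpotent $p$-characters}
Let $\chi$ be homogeneous. Put
$$
Q:=U_{\chi,\cS}(\g)\Big/\sum_{i=1}^dU_{\chi,\cS}(\g)Y_i,\qquad
V^Y:=\{v\in V\mid Y_1v=\dots=Y_dv=0\},
$$
where $V$ is a $U_{\chi,\cS}(\g)$-module. As $U(\g,\chi)$ commutes with the $Y_i$, it acts on $Q$ on the right and on $V^Y$ on the left.

\begin{Theorem}\label{T:nilp}
Let $\g$ be the Lie algebra of any connected reductive group and let $\chi\in\g^*$ be nilpotent. More generally, let $\chi$ be a homogeneous form on any restricted Lie algebra $\g$.
\begin{enumerate}
\item[(i)] There is an isomorphism of $Z_p(\g,\chi)$-algebras $U_{\chi,\cS}(\g)\cong\Mat_{p^{d_\chi}}U(\g,\chi)$.
\item[(ii)] The regular module $U_{\chi,\cS}(\g)$ is a direct sum of $p^{d_\chi}$ copies of $Q$, and $\End(Q)^\op\cong U(\g,\chi)$.
\item[(iii)] The functors $V\mapsto V^Y$ and $Q\otimes_{U(\g,\chi)}(-)$ are inverse equivalences between the module categories of $U_{\chi,\cS}(\g)$ and $U(\g,\chi)$.
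\end{enumerate}
\end{Theorem}

\begin{proof}
By Theorem~\ref{T:darboux}, the algebra $U_{\chi,\cS}(\g)$ is the tensor product over $\kk$ of $U(\g,\chi)$ and the reduced Weyl algebra generated by the $X_i,Y_i$. The latter is $\Mat_{p^d}(\kk)$, and its simple module is its quotient by the left ideal generated by the $Y_i$. So $Q$ is the module of columns over $U(\g,\chi)$. Since $V^Y=\Hom(Q,V)$, all three parts follow.
\end{proof}

We check that this contains the theorem of Goodwin and Topley. Suppose that the standard hypotheses hold, and take the integral good grading, the slice $e+\fv$ and the subalgebra $\fm$ used in \cite[\S9]{GT}. Thus $m=2$, and $\fm\sub\bigoplus_{j\le-1}\g(j)$. Let $\fa$ be the orthogonal space of $\fv$ for the invariant form. Then $\fm$ is a graded Lagrangian subspace of $\fa$, so we may take $b_1,\dots,b_d$ to be a basis of $\fm$.

\begin{Proposition}\label{P:compare}
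With these choices $U_{\chi,\cS}(\g)=U_{\chi,\fv}(\g)$ and $U(\g,\chi)\cong U(\g,e)$, and $V^Y$ is the space of $v\in V$ with $xv=\chi(x)v$ for all $x\in\fm$.
\end{Proposition}

\begin{proof}
The grading is good, so the first claim follows from Theorem~\ref{T:PBW}(iii). The elements $\bar x_j$ and $\bar a_j$ have Kazhdan degree at least $1$, and $\hbar$ has degree $2$. So a monomial \eqref{e:monomials} with $\bl=0$ has Kazhdan degree at least its order. But $Y_i-\bar b_i$ has order at least $2$ and Kazhdan degree at most $1$. Hence $Y_i$ lies in the left ideal generated by the $\bar b_j$, and $Q$ maps onto
$$
Q':=U_{\chi,\fv}(\g)\Big/\sum_jU_{\chi,\fv}(\g)\bar b_j .
$$
Both modules are free of rank $p^{r+d}$ over $\kk[\cS^{(1)}]$, so $Q=Q'$. Finally, $\End(Q')^\op\cong U(\g,e)$ by \cite[Corollary~7.8 and Theorem~9.2]{GT}.
\end{proof}

\subsection{Arbitrary $p$-characters}
For any $\chi\in\g^*$ and any slice $\cS$ as in \S\ref{ss:slices}, the ring $\kk[[z]]:=\kk[[z_1,\dots,z_r]]$ is the completion of $\kk[\cS^{(1)}]$ at $\chi$. Put $U^\wedge_{\chi,\cS}(\g):=U(\g)\otimes_{Z_p(\g)}\kk[[z]]$.

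\begin{Theorem}\label{T:general}
Let $\g$ be the Lie algebra of any connected reductive group over $\kk$, and let $\chi\in\g^*$ be arbitrary.
\begin{enumerate}
\item[(i)] Every finite dimensional $U_\chi(\g)$-module has dimension divisible by $p^{d_\chi}$.
\item[(ii)] There is a $\kk[[z]]$-algebra $U^\wedge(\g,\chi)$, unique up to isomorphism, such that
$$
U^\wedge_{\chi,\cS}(\g)\cong\Mat_{p^{d_\chi}}U^\wedge(\g,\chi).
$$
It is free of rank $p^{\dim\g^\chi}$ over $\kk[[z]]$, and its module category is equivalent to that of $U^\wedge_{\chi,\cS}(\g)$.
\item[(iii)] The algebra $U_\chi(\g,\chi):=U^\wedge(\g,\chi)/(z_1,\dots,z_r)$ satisfies \eqref{e:main}. After extending scalars, it is the generic fibre of a flat deformation of $\kk[\bar x_1,\dots,\bar x_r]/(\bar x_1^p,\dots,\bar x_r^p)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\Omega$ be an algebraic closure of $\kk((\hbar))$, viewed as a $C$-algebra by $z_j\mapsto0$. In $\cA\otimes_C\Omega$ the elements $\hbar^{-1}x$, for $x\in\g$, satisfy the relations of $U[\hbar^{-p}\chi^p]$, and the two algebras have the same dimension. So Corollary~\ref{C:scale} and \eqref{e:matrix} give
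\begin{equation}\label{e:final}
U_\chi(\g)\otimes\Omega\cong U[\hbar^{-p}\chi^p]\cong\cA\otimes_C\Omega\cong\Mat_{p^d}(\cW\otimes_C\Omega).
\end{equation}
This proves (i).

The algebra $U^\wedge_{\chi,\cS}(\g)$ is finite over a complete local ring. So it is semiperfect, and the Krull--Schmidt theorem holds for its finitely generated modules. Its simple modules $L$ are those of $U_\chi(\g)$, and the projective cover of $L$ occurs $\dim L$ times in the regular module. By (i), the regular module is a direct sum of $p^d$ copies of a projective generator $P$, which is unique up to isomorphism. Put $U^\wedge(\g,\chi):=\End(P)^\op$. This gives the isomorphism in (ii), and any such isomorphism arises in this way. The algebra is a direct summand of a free $\kk[[z]]$-module, so it is free, of rank $p^{\dim\g-2d}$. The equivalence is $\Hom(P,-)$.

Reducing modulo the $z_j$ gives \eqref{e:main}. The same uniqueness argument, applied to \eqref{e:final}, shows that $U_\chi(\g,\chi)\otimes\Omega\cong\cW\otimes_C\Omega$. By Theorem~\ref{T:darboux}(iii), the algebra $\cW/(z_1,\dots,z_r)$ is free over $\kk[[\hbar]]$ with the stated special fibre.
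\end{proof}

For nilpotent $\chi$, uniqueness shows that $U^\wedge(\g,\chi)\cong U(\g,\chi)\otimes_{Z_p(\g,\chi)}\kk[[z]]$. So this completion does not depend on the choices made in Theorem~\ref{T:darboux}.

\begin{Remark}\label{R:G2}
The exponent $d_\chi$ cannot be replaced by $\frac12\dim G\cdot\chi$, even if goodness of $p$ is the only standard hypothesis that fails. Let $G$ have type $\mathrm G_2$ and let $p=2$, so that $G$ is simply connected and $\g$ has a non-degenerate invariant form. Grade $\g$ by the coefficient of the short simple root. Then $\g(-1)$, $\g(-2)$ and $\g(-3)$ have dimensions $2$, $1$ and $2$. The bracket on $\g(-1)$ has structure constant $\pm2=0$, so $\mathfrak q:=\bigoplus_{j\ge-1}\g(j)$ is a restricted subalgebra of codimension $3$.

A nonzero form $\chi$ supported on $\g(-2)$ vanishes on $\mathfrak q$. So $U_\chi(\g)\otimes_{U_0(\mathfrak q)}\kk$ is a $U_\chi(\g)$-module of dimension $2^3$. But $\chi$ is dual to a short root vector, whose orbit has dimension $8$, see \cite[Chapter~22]{LS}. Hence \eqref{e:GT} is false here.
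\end{Remark}

\begin{Remark}\label{R:limits}
Reductivity cannot be dropped from Theorem~\ref{T:general}. Part (i) fails for the semidirect product of $\mathbb G_m$ with the group of Witt vectors of length two, see \cite[Example~6.7]{Sh}, and so Corollary~\ref{C:scale} fails for this group as well. For reductive groups, the exponent $d_\chi$ is optimal under the standard hypotheses by \cite{PT}, and also in Remark~\ref{R:G2}. Whether $U_\chi(\g,\chi)$ has a one-dimensional module for all $G$, $p$ and $\chi$ is not decided here.
\end{Remark}

\end{document}
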